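\documentclass[a4paper,11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}
\newcommand{\F}{\mathbb{F}}
\newcommand{\scs}{\mathrm{scs}}
\newcommand{\NP}{\ensuremath{\mathbf{NP}}}
\newcommand{\QP}{\ensuremath{\mathbf{QP}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\title{The Complexity of Approximating\\ Shortest Common Supersequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study how well a shortest common supersequence of $k$ strings over an
unbounded alphabet can be approximated. Concatenating the strings achieves
ratio $k$. In 1995 Jiang and Li ruled out ratio $\log^\delta k$, for some
$\delta>0$, unless \NP\ has quasi-polynomial time algorithms. Under the same
assumption we rule out ratio $k^{1-\varepsilon}$ for every $\varepsilon>0$,
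so the exponent achieved by concatenation is optimal. The reduction is
deterministic and does not use the PCP theorem. We also consider ratios that
depend on the total length $N$ of the strings. We show that ratio
$2^{\log^{1-\varepsilon}N}$ is \NP-hard to achieve, where \NP-hardness was
previously known for constant ratios, and that the Exponential Time Hypothesis
excludes ratio $N^{\gamma/\log\log N}$ for some $\gamma>0$. Finally, we
transfer these two bounds to the game Flood-It.
\end{abstract}

\section{Introduction}

In the \emph{shortest common supersequence} problem, SCS, we are given $k$
strings and look for a shortest string from which each of them can be obtained
by deleting letters. One solution is always at hand: write the strings one
after another. Often we can do much better by letting them share letters. For
example, $abc$, $bca$ and $cab$ all fit inside $abcab$, because each can start
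at a different place. The question is how much of this sharing an efficient
algorithm can find. The known algorithms guarantee only a ratio linear in $k$,
whereas the known lower bound is a small power of $\log k$.

In this paper we determine the exponent of $k$. For every $\varepsilon>0$, no
polynomial time algorithm approximates SCS within $k^{1-\varepsilon}$ unless
\NP\ is contained in \QP, deterministic quasi-polynomial time
(Theorem~\ref{thm:main}). On the way we prove that it is \NP-hard to
approximate SCS within $2^{\log^{1-\varepsilon}N}$, where $N$ is the total
length of the strings (Theorem~\ref{thm:np}). Under the Exponential Time
Hypothesis (ETH) this factor rises to $N^{\gamma/\log\log N}$
(Theorem~\ref{thm:eth}).

The hardness proof for Flood-It by Clifford, Jalsenius,
Montanaro and Sach~\cite{CJMS} treats a supersequence as one sequence of
moves acting on many separate gadgets at once. That proof makes costs add up by
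using disjoint alphabets, and it repeats each gadget so often that attending to
a single copy does not pay. Similar devices appear inside our strings,
where the copies of a gadget run cyclically through all values
of some parameter. As in the example above, a string can then make a hidden
choice through the place where it starts. Nesting such choices lets the strings
verify a solution to an \NP-hard problem that is written only in the
supersequence.

\vskip 3pt
\noindent\emph{History and related work:}
SCS was proved \NP-hard by Maier~\cite{Maier}, and for two letters by R\"aih\"a
and Ukkonen~\cite{RU}. Jiang and Li~\cite{JL} used feedback vertex set and a
product of instances to show that every constant ratio is \NP-hard, and that
ratio $\log^\delta k$ is impossible for some $\delta>0$ unless
$\NP\subseteq\QP$. To our knowledge these have remained the best lower bounds
in terms of $k$ or $N$. On the algorithmic side, Fraser and Irving~\cite{FI}
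obtained ratio $(k+3)/4$. Bhatia, Khuller and Naor~\cite{BKN} proved hardness
for a weighted scheduling relative of SCS, and Das and Sun~\cite{DasSun}
recently connected resource scheduling to SCS over a fixed alphabet. We do not
consider fixed alphabets here.

Polynomial inapproximability is known for the related problem of shortest reset
words~\cite{GS}. There the gadgets are automata, which can branch on the letter
that they read, whereas a string can only wait for its next letter. Ratios that
are almost linear in the number of objects, rather than in the input size, were
ruled out for 2-CSPs under ETH by Dinur and Manurangsi~\cite{DM}.

Several of our tools come from elsewhere. The games of Section~\ref{sec:games}
are special instances of minimum monotone satisfying
assignment~\cite{ABMP,DS}, a problem for which Marx~\cite{Marx} created gaps by
hashing. The extra property that we need from them is a form of perfect zero
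knowledge~\cite{GMR}. The test of Section~\ref{sec:grid} combines polynomial
secret sharing~\cite{Shamir,BGW} with the comparison of rows and columns
familiar from low degree testing~\cite{AS}. Section~\ref{sec:number} uses the
arithmetisation of square span programs~\cite{DFGK}, an expansion property of
multiplicity codes~\cite{Kopparty,KT}, and a product in the spirit of Jiang and
Li's.

\subsection{Notation and definitions}

For a family $S$ of strings, $\scs(S)$ is the length of a shortest common
supersequence, $k$ is the number of strings and $N$ is their total length.
Logarithms are to base 2, and $\QP=\mathbf{DTIME}(2^{\log^{O(1)}n})$. By
\cite{IPZ}, ETH implies that 3SAT cannot be solved in time $2^{o(n)}$, where
$n$ counts both variables and clauses. All our lower bounds apply even to
algorithms that only estimate $\scs(S)$. The instances that we reduce from are
assumed to be sufficiently large in terms of the constants involved.

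\section{The obvious algorithms}

Let $\ell$ be the length of the longest input string and let $\Sigma$ be the
set of letters that occur. Then $\scs(S)\geq\max\{\ell,|\Sigma|\}$. The
concatenation has length $N\leq k\ell$, so its ratio is at most
$\min\{k,N/|\Sigma|\}$. Writing out the alphabet $\ell$ times also gives a
common supersequence, with ratio at most $|\Sigma|$. The better of the two
therefore has ratio at most $\min\{k,\sqrt N\}$. Our lower bounds should be
compared with this.

\section{Turning games into strings}\label{sec:games}

Our reductions go through an intermediate problem. A \emph{game} has a set $E$
of \emph{players}, a space of \emph{moves} $\Gamma=\F_p^d$ with $p$ prime and
$d\geq1$, and a rooted ordered tree with $m$ leaves, all at depth $h$. For every
player $e$, leaf $v$ and $g\in\Gamma^h$ it specifies a letter $\lambda_e(v,g)$.
Letters are tagged with their leaf, so different leaves have disjoint
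alphabets.

A \emph{play} assigns a move to every internal node. In this play, $e$
\emph{uses} the letter $\lambda_e(v,g)$ at each leaf $v$, where $g$ lists the
moves on the path to $v$. A set $T$ of letters \emph{serves} $e$ if there is a
play in which $e$ uses only letters of $T$. In the games that we build from
no-instances, only large sets will serve all the players.

Yes-instances need more than a small serving set, because the strings have to
be written down without knowing a solution. A \emph{dealer of cost $K$}
\emph{offers} a set $\Lambda(v,t)$ of at most $K$ letters for every leaf $v$ and
every sequence $t\in\Gamma^h$ of \emph{masks}. We require each player $e$ to
have \emph{offsets} $o_e(u,\cdot)\in\Gamma$, depending on the internal node $u$
and the masks above it, with the following property. If $u_1,\dots,u_h$ are the
internal nodes on the path to a leaf $v$, then for all $t\in\Gamma^h$,
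\begin{equation}\label{eq:dealer}
 \lambda_e(v,g)\in\Lambda(v,t),\qquad\text{where }
 g_i=t_i+o_e(u_i,t_1,\dots,t_{i-1}).
\end{equation}
Thus the offers are the same for everyone, and each player follows the masks at
a shift of her own.

We first show that a supersequence gains little by treating the copies of a
gadget in different ways.

\begin{lemma}\label{lem:blocks}
Suppose that each string of $S$ is a concatenation of $R$ non-empty blocks.
Then we can choose one block from each string so that the chosen blocks have a
common supersequence of length at most $12\log^2(4N)\cdot\scs(S)/R$.
\end{lemma}
\begin{proof}
Embed the strings in a shortest common supersequence $W$. Each block spans an
interval of $W$, and the intervals of any one string are disjoint. For
$0\leq i\leq\lceil\log|W|\rceil$ and $j\geq0$, let \emph{window} $(i,j)$ consist
of the positions of $W$ from $j2^i+1$ to $(j+2)2^i$. The windows have total
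length at most $2|W|\log(4N)$.

Assign each interval whose length lies in $(2^{i-1},2^i]$ to a window $(i,j)$
that contains it. At most three intervals of one string are assigned to the
same window. Hence every string has at least $R/3$ windows that each contain
one of its blocks as a subsequence.

Keep each window independently with probability $\pi=\min\{1,3\ln(4k)/R\}$. The
probability that some string loses all its windows is at most $1/4$. With
probability at least $1/2$, the kept windows have total length at most
$4\pi|W|\log(4N)$. So some outcome has this length bound and keeps a window for
every string. Concatenating the kept windows proves the lemma. \qed
\end{proof}

\begin{lemma}\label{lem:strings}
From a game with $k$ players we can construct a family $S$ of $k$ strings, each
of length $\ell=m(dp)^{dh}$, such that the following hold with
$C=12\log^2(4k\ell)$.
\begin{enumerate}
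\item[(a)] If there is a dealer of cost $K$, then $\scs(S)\leq 3^hK\ell$.
\item[(b)] If every set that serves all players has at least $mL$ letters, then
$\scs(S)\geq L\ell/C^h$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a node $u$ at depth $i$ and $g\in\Gamma^i$ we define a string
$\sigma_e(u,g)$. At a leaf it is the letter $\lambda_e(u,g)$. At an internal
node it consists of $R=(dp)^d$ blocks, one for each $z\in\{0,\dots,dp-1\}^d$ in
lexicographic order. Block $z$ is the concatenation of
$\sigma_e(u',(g,z\bmod p))$ over the children $u'$ of $u$. The family $S$
consists of the strings at the root, which have length $mR^h=\ell$.

(a) Define strings $\tau(u,t)$ in the same way, except that a leaf lists the
letters of $\Lambda(u,t)$ and $z$ ranges over $\{0,\dots,(d+1)p-1\}^d$. The
string at the root has length at most $(1+1/d)^{dh}K\ell\leq3^hK\ell$. We claim
that $\sigma_e(u,g)$ is a subsequence of $\tau(u,t)$ whenever $g$ is obtained
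from $t$ by adding the offsets of $e$. At a leaf this is~\eqref{eq:dealer}. At
an internal node let $b\in\{0,\dots,p-1\}^d$ represent $-o_e(u,t)$. By
induction, block $z$ of $\sigma_e(u,g)$ is a subsequence of block $z+b$ of
$\tau(u,t)$, where the addition is over the integers. The map $z\mapsto z+b$
preserves lexicographic order, which proves the claim.

(b) Let $u$ have height $j$, and suppose that each player $e$ has made
arbitrary moves $g^e$ above $u$. We claim that the players can choose moves in
the subtree of $u$ so that together they use at most
\[
 (C/R)^j\cdot\scs\bigl(\{\sigma_e(u,g^e):e\in E\}\bigr)
\]
distinct letters there. At a leaf this holds with equality. Otherwise, use
Lemma~\ref{lem:blocks} to choose a block, and hence a move at $u$, for each
player. The chosen blocks have a common supersequence whose length is at most
$C/R$ times the above value of $\scs$. The children of $u$ have disjoint
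alphabets. Restricting this supersequence to each of those alphabets gives a
common supersequence for each child, and their lengths add up to at most its
length. Induction on the children proves the claim. At the root we get
$mL\leq(C/R)^h\scs(S)$, as required. \qed
\end{proof}

We call $L/(K(3C)^h)$ the \emph{gap}. An algorithm with a smaller approximation
ratio distinguishes (a) from (b). The letters in our games are given by simple
polynomial arithmetic, so the strings can be written down in time polynomial in
their total length.

We describe games with the following conventions. A move may come from any
$\F_p$-space of dimension at most $d$. Formally it is the image of an element of
$\Gamma$ under a fixed linear surjection, through which offsets are lifted. When
a player \emph{shows} some letters at a node, we attach one leaf to that node
for each letter. Short paths are padded with nodes whose moves are ignored.

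\section{The grid test}\label{sec:grid}

We now build a gadget that forces players who share few letters to agree with
one of a few polynomials. Fix an integer $A\geq2$ and put
\[
 a=2A+1,\qquad r=aA+1,\qquad B=A(r+1).
\]
Let $q,s\geq1$ be further constants. It will be important that $B$ does not
depend on them. Let $\F$ be a finite field of characteristic $p$ and let
$\Omega$ be a set of $\omega$ non-zero elements of $\F$. Every player holds
\emph{keys}
\[
 (\rho_1,\dots,\rho_q,\alpha_1,\dots,\alpha_r)\in\Omega^{q+r}.
\]
Probabilities over keys refer to the uniform distribution. For $y,f\in\F[X]$ we
write $y\sim f$ if $(X-\rho_i)^s$ divides $y-f$ for every $i$.

A \emph{test} is a subtree in which the letters of a player depend only on her
keys, her moves in the subtree, and an \emph{input} $y\in\F[X]$ that she has
computed from her earlier moves. Serving sets and dealers for a test are
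defined as for a game. The dealer will hold a polynomial $f$ computed from the
earlier masks. His offers may depend on $f$, and the offsets may depend on $f$,
$y$ and the keys. This is consistent with~\eqref{eq:dealer}, since for a given
player the earlier masks determine both $f$ and $y$.

Let $V$ be a finite-dimensional subspace of $\F[X]$, and let $G(X,Y)$ have
degree at most $r$ in $Y$ with coefficients in $V$. For $\rho,\alpha\in\Omega$,
the \emph{row} of $G$ at $\rho$ is the pair $(\rho,\,G\bmod(X-\rho)^s)$ and the
\emph{column} of $G$ at $\alpha$ is the pair $(\alpha,G(X,\alpha))$. In the
\emph{grid test} for $V$, a player with input $y\in V$ makes one move
$(g_1,\dots,g_r)\in V^r$. She forms
\[
 G=y+g_1Y+\dots+g_rY^r
\]
and shows its rows at $\rho_1,\dots,\rho_q$ and its columns at
$\alpha_1,\dots,\alpha_r$.

\begin{lemma}\label{lem:grid}
The grid test has the following properties.
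\begin{enumerate}
\item[(a)] For every $f\in V$ there is a dealer of cost $\omega$ that works for
all keys and all inputs $y\sim f$.
\item[(b)] For every set $T$ of at most $\omega^A$ letters there is a list
$\cL\subseteq V$ with $|\cL|\leq\omega^B$ such that the following holds for all
but a $2r^r/\omega$ fraction of the keys. Whenever $T$ serves the test on an
input $y$, we have $y\sim f$ for some $f\in\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given the mask $(t_1,\dots,t_r)$, the dealer forms $H=f+\sum_jt_jY^j$. He
offers its $\omega$ rows at each row leaf and its $\omega$ columns at each
column leaf. The player defines her offset $(o_1,\dots,o_r)\in V^r$ by
\[
 (y-f)\prod_{j=1}^r(1-Y/\alpha_j)=(y-f)+\sum_{j=1}^ro_jY^j .
\]
Then $G-H$ equals this polynomial, which vanishes at each $Y=\alpha_j$ and is
divisible by each $(X-\rho_i)^s$. So she shows only rows and columns of $H$.

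(b) Drop the leaf tags and regard $T$ as a set of rows and columns. Any $r+1$
columns of $T$ at distinct points are columns of a unique polynomial $H$ of
degree at most $r$ in $Y$, and its coefficients lie in $V$. Let $\cL$ consist of
the polynomials $H(X,0)$ obtained in this way. Then $|\cL|\leq\omega^B$.

Say that a row $(\rho,P)$ \emph{meets} a column $(\alpha,Q)$ if
$P(X,\alpha)\equiv Q$ modulo $(X-\rho)^s$. Call an $a$-tuple $c$ of columns of
$T$ \emph{sharp} if, for every $i$, exactly one row of $T$ at $\rho_i$ meets all
the columns in $c$. In that case let $\Omega(c)$ be the set of points $\alpha$
at which some column of $T$ meets all $q$ of these rows. Neither sharpness nor
$\Omega(c)$ depends on the keys $\alpha_1,\dots,\alpha_r$. We exclude two
events.
\begin{enumerate}
\item Two distinct rows of $T$ at the same point agree at
$Y=\alpha_1,\dots,\alpha_a$. Two such rows agree for at most $r$ values of $Y$,
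so this has probability at most $\omega^{2A}(r/\omega)^a\leq r^r/\omega$.
\item Some sharp tuple $c$ has $|\Omega(c)|\leq r$ and
$\alpha_1,\dots,\alpha_r\in\Omega(c)$. For any fixed $\rho_1,\dots,\rho_q$ this
has probability at most $\omega^{aA}(r/\omega)^r=r^r/\omega$.
\end{enumerate}
Suppose that neither event occurs and that a player with input $y$ shows only
letters of $T$. Each of her rows meets each of her columns. As the first event
fails, the tuple $c$ of her first $a$ columns is sharp, and the rows that it
determines are hers. Hence $\alpha_1,\dots,\alpha_r\in\Omega(c)$. As the second
event fails, $|\Omega(c)|\geq r+1$.

So $T$ has $r+1$ columns at distinct points that meet all her rows. Let $H$
interpolate them. Modulo $(X-\rho_i)^s$, her polynomial $G$ agrees with $H$ at
$r+1$ values of $Y$, and therefore identically. Setting $Y=0$ gives
$y\sim H(X,0)\in\cL$. \qed
\end{proof}

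Both of the following sections fix a polynomial $Z$ with no root in $\Omega$ and
use the space
\[
 M=\{Zg: g\in\F[X],\ \deg g<qs\}.
\]
For any keys, $\Pi=\prod_i(X-\rho_i)^s$ has degree $qs$ and is coprime to $Z$.
So $M$ contains exactly one member of each residue class modulo $\Pi$. We write
$[f]$ for the member of $M$ congruent to $f$, and $[f/Z]$ for the member $y$
with $Zy\equiv f$ modulo $\Pi$. Note that $[f]\sim f$, and that $f\sim Zf_1$
implies $[f/Z]\sim f_1$.

\section{Hardness in the length of the input}\label{sec:length}

The grid test already gives a strong \NP-hardness result when combined with the
following theorem.

\begin{fact}[Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS}]\label{fact:qs}
For every constant $0<\beta<1$ there is a constant $D$ for which the following
is \NP-hard. Given $n$ quadratic equations over a field $\F$ with
$\log|\F|=\Theta(\log^\beta n)$, each in at most $D$ variables, distinguish the
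case where they have a common solution from the case where every assignment
satisfies at most a $2/|\F|$ fraction of them.
\end{fact}

\begin{theorem}\label{thm:np}
For every $0<\varepsilon<1$, it is \NP-hard to approximate SCS within
$2^{\log^{1-\varepsilon}N}$.
\end{theorem}
\begin{proof}
We reduce from Fact~\ref{fact:qs} with $\beta>1-\varepsilon$, and identify an
equation $P=0$ with $P$. Give each variable $x$ a colour
$\chi(x)\in\{1,\dots,D^2\}$. Under a random colouring, the expected number of
equally coloured pairs of variables in an equation is less than $1/2$. By the
method of conditional expectations we find a colouring in which at least half
of the equations have no such pair, and we discard the other equations. Let $n$
now be the number that remain. In a no-instance, at most a $4/|\F|$ fraction of
them can be satisfied.

Take $A=2$, $s=1$, $q=(D+1)B+1$, $\omega=\lfloor|\F|^{1/q}\rfloor$ and $Z=X$.
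Let $V$ be the space of polynomials of degree at most $2q$. There is one player
for each equation $P$ and each choice of keys. At the root she makes a move
$(g_1,\dots,g_{D^2})\in M^{D^2}$ and computes
\[
 y_x=g_{\chi(x)}\ \text{ for each variable $x$ of $P$},\qquad
 y_P=\bigl[P\bigl((y_x)_x\bigr)/X\bigr].
\]
Below the root there is a grid test $(P',z)$ for $V$, for every equation $P'$
and every $z$ that is either $P'$ itself or a variable of $P'$. If the player
has computed $y_z$ then she runs this test on input $y_z$. Otherwise she shows a
blank at each of its leaves. The game has depth 2 and $m=O(n)$ leaves.

Suppose first that $\xi$ is a common solution. Given the mask
$(t_1,\dots,t_{D^2})$ at the root, the dealer puts
\[
 f_x=\xi_x+t_{\chi(x)},\qquad f_P=P\bigl((f_x)_x\bigr)/X
\]
for all $x$ and $P$. Since $f_x(0)=\xi_x$, the division is exact and $f_P\in V$.
A player for $P$ takes the offset $[\xi_x]$ in coordinate $\chi(x)$ for each
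variable $x$ of $P$, which is possible because these colours are distinct. Then
$y_z\sim f_z$ for every $y_z$ that she computes. In the test $(P',z)$ the dealer
applies Lemma~\ref{lem:grid}(a) to $f_z$ and also offers the blank. His cost is
$\omega+1$.

Suppose next that a set $T$ of at most $\omega^2n/2$ letters serves all players.
Call $P$ \emph{light} if at most $\omega^2$ letters of $T$ belong to the tests
$(P,\cdot)$. At least half of the equations are light. For each $z$ that is a
light equation or a variable of one, fix a test $(P',z)$ with $P'$ light, and
let $\cL_z$ be its list from Lemma~\ref{lem:grid}(b).

Fix a light $P$ and consider the polynomials
\[
 \Delta=P\bigl((f_x)_x\bigr)-Xf_P,\qquad f_x\in\cL_x,\ f_P\in\cL_P .
\]
There are at most $\omega^{(D+1)B}=\omega^{q-1}$ of them, each of degree at most
$4q$. Every player for $P$ is served, and her inputs satisfy
$Xy_P\sim P((y_x)_x)$. By Lemma~\ref{lem:grid}(b), with probability
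$1-O(1/\omega)$ over her keys some $\Delta$ vanishes at all of
$\rho_1,\dots,\rho_q$. The probability that some non-zero $\Delta$ does so is at
most $\omega^{q-1}(4q/\omega)^q=O(1/\omega)$. Hence some $\Delta$ is zero, and
the corresponding values $f_x(0)$ satisfy $P$.

Now pick each $f_x$ independently and uniformly from $\cL_x$ and assign $f_x(0)$
to $x$. The expected fraction of satisfied equations is at least
$\omega^{-DB}/2>4/|\F|$. It follows that in a no-instance there is no such $T$.

We apply Lemma~\ref{lem:strings} with $K=\omega+1$ and $L=\omega^2n/(2m)$. There
are $n\omega^{q+r}$ players and $d=O(\log_p|\F|)$, so
$(dp)^d=|\F|^{O(\log\log|\F|)}=n^{o(1)}$. Thus $N$ is polynomial in $n$. The gap
is at least $\omega/O(\log^4N)$ and $\log\omega=\Theta(\log^\beta N)$, so the gap
exceeds $2^{\log^{1-\varepsilon}N}$. \qed
\end{proof}

\section{Hardness in the number of strings}\label{sec:number}

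In the previous reduction each string is concerned with one equation out of
$n$, and the gap is far smaller than $k$. We now let every player check the
whole instance. We first construct a game in which a yes-instance has a dealer
of cost $\omega$, while in a no-instance $\omega^A$ letters serve fewer than
half of the players. We then take a product of this game to bring the gap close
to the number of players.

We reduce from \textsc{Not-All-Equal-3Sat}, which is
\NP-complete~\cite{Schaefer}. Let $n$ be the number of variables plus the number
of clauses. Fix a constant $A\geq3$ and put $s=8A$ and $q=2B+2$. Let
$\omega\geq n^5$ be a power of two, to be chosen later. We take a prime $p$
between $2\omega$ and $4\omega$, found in time polynomial in $\omega$, and set
\[
 \F=\F_p,\qquad \Omega=\{n+1,\dots,n+\omega\},\qquad Z=\prod_{j=1}^n(X-j).
\]
Constants hidden in $O(\cdot)$ may depend on $A$.

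We need to test membership in spaces of dimension about $n$. A single grid test
would have exponentially many moves, so we will split the space repeatedly. Each
split could square the size of the list in Lemma~\ref{lem:grid}(b), and the next
lemma is what prevents this. It is a special case of the expansion of
multiplicity codes shown by Kalev and Ta-Shma~\cite{KT}, and we include a proof
by the method of~\cite{Kopparty,KT}. The \emph{residue} of $f$ at $\rho\in\Omega$
is the pair $(\rho,\,f\bmod(X-\rho)^s)$. Given a set of residues, call $f$
\emph{popular} if at least $\sqrt\omega$ of its residues are in the set.

\begin{lemma}\label{lem:popular}
For any set of at most $\omega^A$ residues, at most $\omega^{A+1}$ polynomials
of degree less than $2n$ are popular.
\end{lemma}
\begin{proof}
The residue of $f$ at $\rho$ determines the point
$(\rho,f(\rho),f'(\rho),\dots,f^{(s-1)}(\rho))$. Let
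$b=\lfloor\omega^{1/8}\rfloor$. Since $(b+1)^{s+1}>\omega^A$, there is a non-zero
polynomial $Q_0(X,Y_0,\dots,Y_{s-1})$, of degree at most $b$ in each variable,
that vanishes at the points of all the given residues. As long as $Q_i$ involves
some $Y_j$, take the largest such $j$ and put
$Q_{i+1}=\partial Q_i/\partial Y_j$. This is non-zero because $b<p$. After at
most $sb$ steps we reach a non-zero polynomial in $X$ alone.

Let $f$ be popular and write $Q_i^f=Q_i(X,f,f',\dots,f^{(s-1)})$. This polynomial
in $X$ has degree less than $2n(s+1)b<\sqrt\omega$. Hence $Q_0^f=0$, and there
is an $i<sb$ with $Q_i^f=0$ and $Q_{i+1}^f\neq0$. By the same degree bound there
is a $\rho$ with $Q_{i+1}^f(\rho)\neq0$ at which the residue of $f$ is in the
given set.

We claim that $i$ and this residue determine $f$. Let $Y_j$ be the last variable
of $Q_i$. Differentiating the identity $Q_i^f=0$ a total of $l\geq1$ times gives
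\[
 Q_{i+1}^f\cdot f^{(j+l)}=R_{i,l}\bigl(X,f,f',\dots,f^{(j+l-1)}\bigr)
\]
for a polynomial $R_{i,l}$ that does not depend on $f$. Evaluating at $\rho$
determines all the derivatives of $f$ at $\rho$, one after another. As
$\deg f<p$, these determine $f$. So there are at most
$sb\,\omega^A\leq\omega^{A+1}$ popular polynomials. \qed
\end{proof}

Let $v_1,\dots,v_w$ be polynomials of degree less than $2n$, where
$1\leq w\leq2n$, and let $V=M+\mathrm{span}(v_1,\dots,v_w)$. In the \emph{tree
test} for $V$, a player with input $y\in M$ shows the residues of $y$ at
$\rho_1,\dots,\rho_q$ and continues as follows.
\begin{description}
\item[Case 1 ($w=1$).] She runs the grid test for $V$ on $y$.
\item[Case 2 ($w>1$).] Let $V_0$ be spanned by $M$ and
$v_1,\dots,v_{\lfloor w/2\rfloor}$, and let $V_1$ be spanned by $M$ and the
remaining $v_i$. She makes a move $g\in M$, then runs the tree test for $V_0$ on
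$g$ and the tree test for $V_1$ on $y-g$.
\end{description}
The recursion has $O(n)$ nodes and depth $O(\log n)$. Every move lies in a space
of dimension at most $d=r(qs+1)$, which is a constant.

\begin{lemma}\label{lem:tree}
The tree test has the following properties.
\begin{enumerate}
\item[(a)] For every $f\in V$ there is a dealer of cost $\omega$ that works for
all keys and all inputs $y\sim f$.
\item[(b)] For every set $T$ of at most $\omega^A$ letters there is a list
$\cL\subseteq V$ with $|\cL|\leq\omega^{A+1}$ such that the following holds for
all but an $O(n/\omega)$ fraction of the keys. Whenever $T$ serves the test on
an input $y$, we have $y\sim f$ for some $f\in\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The dealer offers the $\omega$ residues of $f$ at each residue leaf. In
Case~1 he then uses Lemma~\ref{lem:grid}(a). In Case~2 he fixes a decomposition
$f=f_0+f_1$ with $f_0\in V_0$ and $f_1\in V_1$. Given the mask $t\in M$, he
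continues recursively with $f_0+t\in V_0$ and $f_1-t\in V_1$. The player takes
the offset $[f_0]$, so that $g\sim f_0+t$ and $y-g\sim f_1-t$.

(b) We define a list $\cL_u$ at each node $u$ of the recursion, from the bottom
up. In Case~1 the \emph{candidates} at $u$ are the members of the list from
Lemma~\ref{lem:grid}(b). In Case~2 they are the sums $f_0+f_1$, with $f_0$ and
$f_1$ taken from the lists of the two children. Let $\cL_u$ consist of the
candidates that are popular for the residues that $T$ contains at $u$. By
Lemma~\ref{lem:popular}, $|\cL_u|\leq\omega^{A+1}$. Since $2A+2\leq B$, every
node has at most $\omega^B$ candidates.

Call the keys \emph{bad} at $u$ if they are exceptional for the grid test at $u$
(in Case~1), or if $T$ contains at $u$ the residues of some unpopular candidate
at all of $\rho_1,\dots,\rho_q$. The latter has probability at most
$\omega^B\omega^{-q/2}=1/\omega$. So with probability $1-O(n/\omega)$ the keys
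are bad nowhere.

Fix such keys and a play that uses only letters of $T$. We show from the bottom
up that the input $y$ at each node $u$ has $y\sim f$ for some $f\in\cL_u$. First,
$y\sim f$ for some candidate $f$. This follows from Lemma~\ref{lem:grid}(b) in
Case~1, and by adding the two children's inputs in Case~2. The residues that the
player shows at $u$ are then those of $f$, and they lie in $T$. As the keys are
not bad at $u$, the candidate $f$ is popular. We take $\cL$ to be the list at the
top. \qed
\end{proof}

\begin{lemma}\label{lem:basic}
From an instance of \textsc{Not-All-Equal-3Sat} we can construct a game with
$\omega^{q+r}$ players, $m=O(n)$, $h=O(\log n)$ and $d=O(1)$, with the following
properties. For a yes-instance there is a dealer of cost $\omega$. For a
no-instance, every set of at most $\omega^A$ letters serves fewer than half of
the players.
\end{lemma}
\begin{proof}
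We introduce affine forms $\mu_1,\dots,\mu_n$ over $\F$. Each variable
contributes the form $x_i$. Each clause contributes the sum of its three
literals minus one, where a negated literal is written as $1-x_i$. The instance
is a yes-instance exactly when some vector $x$ over $\F$ has
$\mu_j(x)\in\{0,1\}$ for all $j$.

Let $\phi_x$ be the polynomial of degree less than $n$ with
$\phi_x(j)=\mu_j(x)$ for $j=1,\dots,n$. The map $x\mapsto\phi_x-\phi_0$ is
linear. Let $U_1$ be the sum of its image and $M$, and let $U_2$ be the space of
all polynomials of degree less than $2n$. There is one player for each choice of
keys. She makes a move $g\in M$ at the root. She then runs the tree test for
$U_1$ on $g$, and the tree test for $U_2$ on
\[
 \bigl[(\phi_0+g)(\phi_0+g-1)/Z\bigr].
\]

Suppose that $x$ is a solution. Given the mask $t\in M$, the dealer puts
\[
 f_1=\phi_x-\phi_0+t,\qquad f_2=(\phi_x+t)(\phi_x+t-1)/Z .
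\]
The division is exact because $\phi_x+t$ takes only the values 0 and 1 at
$1,\dots,n$. Also $\deg f_2<n+2qs\leq2n$. Thus $f_1\in U_1$ and $f_2\in U_2$.
With the offset $[\phi_x-\phi_0]$, the two inputs of a player are related by
$\sim$ to $f_1$ and $f_2$ respectively, and Lemma~\ref{lem:tree}(a) completes
the dealer.

Now take a no-instance and a set $T$ of at most $\omega^A$ letters. Let $\cL_1$
and $\cL_2$ be the lists of the two tests from Lemma~\ref{lem:tree}(b). If $T$
serves a player whose keys are exceptional for neither test, then one of the
polynomials
\[
 \Delta=(\phi_0+f_1)(\phi_0+f_1-1)-Zf_2,\qquad f_1\in\cL_1,\ f_2\in\cL_2,
\]
vanishes at all of $\rho_1,\dots,\rho_q$. For each $f_1$ we have
$\phi_0+f_1\in\phi_x+M$ for some $x$, so $\Delta(j)=\mu_j(x)(\mu_j(x)-1)$ for
$j=1,\dots,n$. Hence no $\Delta$ is zero. Since
$\deg\Delta<4n\leq\sqrt\omega$, the fraction of players served is at most
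$O(n/\omega)+\omega^{2A+2}\omega^{-q/2}<1/2$. \qed
\end{proof}

The number of players in this game is a large power of $\omega^A$. The next
lemma removes that loss. Informally, the game splits the players into many
classes according to the letters that they use. We hash each class back onto the
players of the game and split it again, until the classes are small.

\begin{lemma}\label{lem:product}
Let $\cG$ be a game with player set $E$, $m$ leaves and depth $h$. Let $|E|$ and
$L$ be powers of two and let $\kappa\geq1$ be an integer. Put $\theta=8|E|^2$ and
$k=\theta L^\kappa$, and let $\cH$ be the set of affine maps from
$\F_2^{\log k}$ to $\F_2^{\log|E|}$. We can construct a game $\cG_\kappa$ with $k$
players, $(|\cH|m)^\kappa$ leaves, depth $\kappa(h+1)$ and the same space of
moves, such that the following hold.
\begin{enumerate}
\item[(a)] If $\cG$ has a dealer of cost $K$, then $\cG_\kappa$ has one of cost
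$K^\kappa$.
\item[(b)] If every set of at most $L$ letters serves fewer than half of the
players of $\cG$, then every set that serves all players of $\cG_\kappa$ has at
least $(|\cH|L/8)^\kappa$ letters.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $E$ with $\F_2^{\log|E|}$. We define games $\cG_0,\dots,\cG_\kappa$ on
the player set $\F_2^{\log k}$. The game $\cG_0$ is a single leaf with a single
letter. The root of $\cG_j$ ignores its move. Below it, for each $\eta\in\cH$,
is a copy of $\cG$ in which player $i$ acts as player $\eta(i)$. Every leaf of
every such copy is replaced by a copy of $\cG_{j-1}$, in which $i$ acts as
herself. The letter that she uses at a leaf is the pair $(x,x')$, where $x$ is
her letter at the replaced leaf, tagged with $\eta$, and $x'$ is her letter in
$\cG_{j-1}$.

(a) The dealer offers the Cartesian product of his offers in $\cG$ and in
$\cG_{j-1}$, and the players keep their offsets from those games.

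(b) We prove by induction on $j$ that if $T$ serves every member of a set $J$ of
players in $\cG_j$, then
\[
 |T|\geq(|\cH|/8)^j\min\{|J|/\theta,\,L^j\}.
\]
Taking $j=\kappa$ and $|J|=k$ then gives the lemma. The case $j=0$ is clear.

For $j\geq1$, fix a play within $T$ for each member of $J$. For a letter $x$ of
copy $\eta$, let $J_x$ be the set of members of $J$ that use $x$. The set
$\{x':(x,x')\in T\}$ serves all of $J_x$ in $\cG_{j-1}$. Therefore
\[
 |T|\geq(|\cH|/8)^{j-1}\sum_{\eta\in\cH}\Phi_\eta,\qquad\text{where}\quad
 \Phi_\eta=\sum_{x\text{ in copy }\eta}\min\{|J_x|/\theta,\,L^{j-1}\}.
\]
It suffices to show that $\Phi_\eta\geq\frac14\min\{|J|/\theta,L^j\}$ for at
least half of the maps $\eta$. If $|J|\leq\theta$, then each term of $\Phi_\eta$
equals $|J_x|/\theta$, and so $\Phi_\eta\geq|J|/\theta$ for every $\eta$.

Suppose that $|J|>\theta$. The values of a random affine map are uniform and
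pairwise independent. By Chebyshev's inequality, a given $e\in E$ has fewer than
$|J|/(2|E|)$ preimages in $J$ with probability at most $4|E|/|J|<1/(2|E|)$. So
for at least half of the maps, every $e$ has at least $|J|/(2|E|)$ preimages in
$J$. Fix such an $\eta$, and call a letter $x$ of copy $\eta$ \emph{heavy} if
$|J_x|\geq\theta L^{j-1}$. If more than $L$ letters are heavy, then
$\Phi_\eta\geq L^j$. Otherwise the heavy letters fail to serve at least half of
$E$. Then at least $|J|/4$ members of $J$ use a letter of copy $\eta$ that is not
heavy, and so $\Phi_\eta\geq|J|/(4\theta)$. \qed
\end{proof}

Our main theorem now follows from Lemmas~\ref{lem:strings}, \ref{lem:basic}
and~\ref{lem:product}.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, no polynomial or quasi-polynomial time algorithm
approximates SCS on $k$ strings within $k^{1-\varepsilon}$, unless
$\NP\subseteq\QP$.
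\end{theorem}
\begin{proof}
Choose $A\geq3$ with $3/(A+1)\leq\varepsilon$, and let
$\omega=2^{\lceil\log n\rceil^2}$. Take the game of Lemma~\ref{lem:basic}, which
has $m=O(n)$ leaves and depth $h=O(\log n)$. Apply Lemma~\ref{lem:product} to it
with $L=\omega^A$ and the constant $\kappa=2(q+r)+1$, and then apply
Lemma~\ref{lem:strings}. The number of strings is
\[
 k=8\,\omega^{2(q+r)+A\kappa}\leq\omega^{(A+1)\kappa}.
\]
Since $|\cH|=2^{O(\log^2\omega)}$, each string has length
\[
 \ell=(|\cH|m)^\kappa(dp)^{d\kappa(h+1)}=2^{O(\log^4n)}.
\]
So the reduction runs in deterministic time $2^{O(\log^4n)}$, and
$C=O(\log^8n)$. For a yes-instance and a no-instance we have, respectively,
\[
 \scs(S)\leq\bigl(3^{h+1}\omega\bigr)^\kappa\ell
 \qquad\text{and}\qquad
 \scs(S)\geq\Bigl(\frac{\omega^A}{8m\,C^{h+1}}\Bigr)^{\kappa}\ell .
\]
Now $8m(3C)^{h+1}=2^{O(\log n\log\log n)}<\omega$. The gap therefore exceeds
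\[
 \omega^{(A-2)\kappa}\geq k^{(A-2)/(A+1)}\geq k^{1-\varepsilon}.
\]
An algorithm as in the statement would thus decide
\textsc{Not-All-Equal-3Sat} in quasi-polynomial time. \qed
\end{proof}

With a larger field, the same game gives a better bound in terms of $N$ than
Theorem~\ref{thm:np}, under a stronger assumption.

\begin{theorem}\label{thm:eth}
There is a $\gamma>0$ such that no polynomial time algorithm approximates SCS
within $N^{\gamma/\log\log N}$, unless ETH fails.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:strings} directly to the game of Lemma~\ref{lem:basic},
with $A=3$ and $\omega=2^{\lceil\sqrt n\rceil}$. Then
$N\leq2^{O(\sqrt n\log n)}$, and the gap is at least
\[
 \frac{\omega^3/m}{\omega(3C)^h}=\frac{\omega^2}{2^{O(\log^2n)}}>\omega .
\]
For a small enough constant $\gamma$ we have $N^{\gamma/\log\log N}\leq\omega$.
The standard reduction from 3SAT to \textsc{Not-All-Equal-3Sat} has linear size,
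so such an algorithm would solve 3SAT in time $2^{O(\sqrt n\log n)}$. \qed
\end{proof}

\section{Approximating Flood-It}

In Flood-It a move recolours the monochromatic region that contains the top left
tile of a square board, and the goal is to make the board monochromatic in as
few moves as possible. The reduction in~\cite[Lemma~1]{CJMS} turns a family $S$,
in polynomial time, into a board that needs exactly $2\,\scs(S)$ moves. It was
used there to rule out constant ratios when the number of colours is unbounded.
A polynomial increase in size affects only the constants $\varepsilon$ and
$\gamma$ in Theorems~\ref{thm:np} and~\ref{thm:eth}, so we obtain the following.

\begin{corollary}
For every $0<\varepsilon<1$, Flood-It on boards with $N$ tiles and an unbounded
number of colours is \NP-hard to approximate within
$2^{\log^{1-\varepsilon}N}$. Under ETH it cannot be approximated in polynomial
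time within $N^{\gamma/\log\log N}$, for some $\gamma>0$.
\end{corollary}

\section{Conclusion and open problems}

Unless $\NP\subseteq\QP$, no efficient algorithm for SCS improves on the
guarantee of concatenation by a factor of $k^\varepsilon$. We leave two
questions open. The first is whether Theorem~\ref{thm:main} holds for polynomial
time algorithms assuming only $\mathbf{P}\neq\NP$. The main obstacle in our
proof is the logarithmic depth of the tree test, as each level multiplies the
length of the strings by a power of $\omega$. The second is the best ratio in
terms of the total length. Under ETH it lies between $N^{\gamma/\log\log N}$ and
$\sqrt N$, and we do not know whether some fixed power of $N$ is hard to achieve.

\end{document}
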